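\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,esint}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}
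\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The 3D inelastic Boltzmann equation with large data]{Global weak solutions to the 3D inelastic Boltzmann equation: large data and non-uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spatially inhomogeneous Boltzmann equation for inelastic hard spheres on the three-dimensional torus, with any restitution coefficient $e\in(0,1)$. For every nonzero continuous initial density with a Gaussian upper bound, of arbitrary size and possibly with vacuum, we construct uncountably many global nonnegative weak solutions. They have finite energy dissipation, involve no renormalization and no defect measure, and satisfy the local balance laws of mass, momentum and energy as equalities. Their total loss of energy can be made arbitrarily small, so Haff's cooling law fails in this class. The proof combines an $h$-principle, obtained by convex integration with clouds of particles that focus in space and time, with a global subsolution in which the gas splits into clusters that never meet.
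\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Background}
The basic kinetic model of a granular gas is the Boltzmann equation for inelastic hard spheres,
\begin{equation}\label{IB}
\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad f(0)=f_0.
\end{equation}
Here $f(t,x,v)\geq0$ is the density of particles at $x\in\T^3=\R^3/\Z^3$ with velocity $v\in\R^3$. Fix a restitution coefficient $e\in(0,1)$. Two particles with relative velocity $z=v-v_*$ leave a collision with the velocities
\begin{equation}\label{rule}
v'=\frac{v+v_*}{2}+\frac{1-e}{4}z+\frac{1+e}{4}|z|\sigma,\qquad v_*'=v+v_*-v',\qquad \sigma\in\mathbb S^2.
\end{equation}
The symmetric bilinear operator $Q$ is defined by
\begin{equation}\label{Qweak}
\int Q(g,h)\phi\dd v=\frac12\iint g(v)h(v_*)\,\cL\phi\dd v\dd v_*,\qquad
\cL\phi:=|z|\fint_{\mathbb S^2}\big(\phi(v')+\phi(v_*')-\phi(v)-\phi(v_*)\big)\dd\sigma.
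\end{equation}
Taylor expansion at $(v+v_*)/2$ gives
\begin{equation}\label{Lbound}
|\cL\phi|\leq\frac12\|\nabla^2\phi\|_{L^\infty}|z|^3,\qquad \cL|v|^2=-\frac{1-e^2}{4}|z|^3.
\end{equation}
Thus mass and momentum are conserved, while the energy $\cE(t):=\iint f|v|^2\dd v\dd x$ formally obeys
\begin{equation}\label{energy}
\cE(t)+\int_0^t\!\!\int_{\T^3}d[f]\dd x\dd\tau=\cE(0),\qquad d[f]:=\frac{1-e^2}{8}\iint f(v)f(v_*)|z|^3\dd v\dd v_*.
\end{equation}

For elastic collisions, DiPerna and Lions \cite{DL} constructed global renormalized solutions for large data. Their argument rests on the $H$-theorem, which is not available when $e<1$. In its place one has \eqref{energy}. By \eqref{Lbound}, the resulting bound on $d[f]$ gives a meaning to the weak form \eqref{Qweak}. It does not, however, prevent $f$ or $f(v)f(v_*)$ from concentrating along a sequence of approximate solutions.

The spatially homogeneous equation is well understood. Its Cauchy theory was developed by Mischler, Mouhot and Rodriguez Ricard \cite{MMR}. Mischler and Mouhot \cite{MM} proved Haff's law \cite{Haff}, which says that the temperature decays like $t^{-2}$.

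In the inhomogeneous case, global solutions are known in special regimes. One-dimensional models were treated by Benedetto, Caglioti and Pulvirenti \cite{BCP,BP}. Alonso \cite{Alonso} considered data close to vacuum. Tristani \cite{Tristani} considered weakly inhomogeneous data in a thermal bath, and Alonso, Lods and Tristani \cite{ALT} a perturbative, nearly elastic regime. Esteban and Perthame \cite{EP} obtained large solutions of the Enskog equation, where collisions are delocalized in space. To our knowledge, global existence for \eqref{IB} with large data in three dimensions has remained open. We refer to the reviews \cite{Villani,CHMR} for the Cauchy problem and the available estimates.

Our approach is convex integration, which De Lellis and Sz\'ekelyhidi \cite{DS1,DS2} brought to fluid dynamics. Wiedemann \cite{W} used it to prove global existence of weak solutions to the Euler equations. Building blocks concentrated in space appear in the work of Buckmaster and Vicol \cite{BV} and of Modena and Sz\'ekelyhidi \cite{MS}, and concentration in time was exploited by Cheskidov and Luo \cite{CL}. In collisional kinetic theory, Gismondi, Golding and Novack \cite{GGN} recently constructed stationary solutions of the isotropic Landau equation by convex integration. The preprint \cite{OAI} presents one initial density with two distinct entropy solutions of the elastic hard-sphere equation.

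\medskip
In this paper we answer two questions about \eqref{IB}, in the class singled out by \eqref{energy}:
\begin{enumerate}[(i)]
\item Do global solutions exist for large, spatially inhomogeneous data?
\item Are such solutions unique, and must they cool down?
\end{enumerate}

\subsection{Formulation of main results}
We write $L^1_k$ for the $L^1$ space with weight $\la v\ra^k$, where $\la v\ra=(1+|v|^2)^{1/2}$.

\begin{definition}\label{def-sol}
A global weak solution to \eqref{IB} is a nonnegative function $f\in C([0,\infty);L^1_3(\T^3\times\R^3))$ with $f(0)=f_0$ such that
\begin{enumerate}[(i)]
\item $d[f]\in L^1((0,\infty)\times\T^3)$;
\item for every $\phi\in C_c^2([0,\infty)\times\T^3\times\R^3)$,
\begin{equation}\label{weak}
\iint f_0\phi(0)\dd v\dd x+\int_0^\infty\!\!\int_{\T^3}\Big(\int f(\partial_t+v\cdot\nabla_x)\phi\dd v+\frac12\iint f(v)f(v_*)\cL\phi\dd v\dd v_*\Big)\dd x\dd t=0.
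\end{equation}
\end{enumerate}
\end{definition}

The last integral converges absolutely by \eqref{Lbound}. If $1$, $v$ and $|v|^2$ are cut off smoothly at scale $R$, their Hessians stay bounded as $R\to\infty$. By dominated convergence, every weak solution therefore satisfies the local balance laws
\begin{equation}\label{local}
\partial_t\int(1,v,|v|^2)f\dd v+\dv_x\int(1,v,|v|^2)\otimes v\,f\dd v=(0,0,-d[f]),
\end{equation}
and the energy equality \eqref{energy} holds for all $t\geq0$.

Our solutions lie in the space
\[
\mathscr X:=\bigcap_{k\geq1}C\big([0,\infty);L^1_k\cap L^{p_k}(\T^3\times\R^3)\big),\qquad p_k:=\frac32-\frac1{2k},
\]
which is complete for the metric
\[
\dist(f,g):=\sum_{k\geq1}2^{-k}\min\Big\{1,\ \sup_{t\geq0}\|f(t)-g(t)\|_{L^1_k\cap L^{p_k}}\Big\}.
\]

\begin{theorem}\label{thm-main}
Let $e\in(0,1)$, and let $f_0\geq0$ be continuous on $\T^3\times\R^3$. Assume that either
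\begin{enumerate}[(a)]
\item $f_0\not\equiv0$ and $f_0\leq C\exp(-\alpha|v|^2)$ for some $C,\alpha>0$, or
\item $f_0>0$ everywhere and $\la v\ra^kf_0$ is bounded for every $k$.
\end{enumerate}
Then, for every $\ve>0$, there are uncountably many global weak solutions $f\in\mathscr X$ to \eqref{IB} such that
\begin{equation}\label{small-loss}
\cE(0)-\ve\leq\cE(t)\leq\cE(0)\qquad\text{for all }t\geq0.
\end{equation}
All of them satisfy \eqref{energy} and \eqref{local}.
\end{theorem}

Let $\bar u:=\iint vf_0/\iint f_0$, and let $\Theta(t):=\iint f|v-\bar u|^2\dd v\dd x$ be the global temperature.

\begin{corollary}\label{cor-Haff}
For every $f_0$ as in Theorem \ref{thm-main} and every $\lambda\in(0,1)$, there are uncountably many global weak solutions with $\Theta(t)\geq\lambda\Theta(0)>0$ for all $t\geq0$. In particular, Haff's law fails for weak solutions, even when $f_0$ does not depend on $x$.
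\end{corollary}

\begin{remark}
(i) No smallness or symmetry is required of $f_0$, and $e$ need not be close to $1$. The solutions have finite moments of all orders and finite entropy at every time.

(ii) The collision operator is understood through \eqref{Qweak}. We do not claim that its gain and loss parts are separately integrable, or that the solutions are mild or renormalized solutions. Nor do we treat data that merely have finite mass and energy.
\end{remark}

Theorem \ref{thm-main} is based on an approximation result. Set $X=(t,x)$, $V=(1,v)$ and
\[
\cT:=\partial_t+v\cdot\nabla_x=V\cdot\nabla_X,\qquad \Phi:=\{\phi\in C(\R^3):\ \cL\phi(v,v_*)\leq0\text{ for all }v,v_*\}.
\]
The cone $\Phi$ consists of the observables that collisions cannot increase. Its elements grow at most polynomially, by Lemma \ref{lem-cone} below. We call a function $f(t,x,v)$ \emph{regular} if it is continuous and if, for every $k$, $\la v\ra^k(|f|+|\cT f|)$ is bounded on bounded time intervals. Here $\cT f$ is taken in the sense of distributions. The \emph{defect} of $f$ is
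\[
D_f:=\cT f-Q(f,f).
\]

\begin{definition}\label{def-sub}
Let $U\subset(0,\infty)\times\T^3$ be open and nonempty. A subsolution with active set $U$ is a regular function $f\geq0$ on $[0,\infty)\times\T^3\times\R^3$ such that
\begin{enumerate}[(i)]
\item $D_f=0$ for almost every $X\notin U$;
\item on $U$, the map $X\mapsto D_f(X)$ is continuous into $L^1_k(\R^3)$ for every $k$, and $\int VD_f\dd v=0$;
\item for each $X\in U$, we have $f(X,\cdot)\not\equiv0$, and $\int D_f(X)\phi\dd v<0$ for every non-affine $\phi\in\Phi$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm-h}
Let $\bar f$ be a subsolution and let $\ve>0$. Then there are uncountably many global weak solutions $f\in\mathscr X$ with $f(0)=\bar f(0)$ and $\dist(f,\bar f)<\ve$.
\end{theorem}

\begin{remark}
A subsolution describes a gas that cools faster than \eqref{IB} prescribes. For example, any positive regular global solution of $\cT g=\Lambda Q(g,g)$ with $\Lambda>1$ is a subsolution. Indeed, if $\cL\phi\equiv0$ then $\pm\phi\in\Phi$, so $\phi$ is affine by Lemma \ref{lem-cone}.
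\end{remark}

\subsection{Strategy of the proof}
The defect is removed by clouds of freely streaming particles that focus at a point of space-time. A cloud with focal radius $r$ and peak density of order $r^{-1}$ has mass of order $r^2$, and a fixed fraction of its particles collide. We place the foci on a space-time lattice of mesh $\delta$, take $r\sim\delta^2$, and keep each cloud for a time of order $\delta$. The clouds then have total mass $O(\delta)$ at each time, yet their collisions have an effect of order one.

The main difficulty is that collisions can only dissipate. A defect can be removed in this way only if it is nonpositive on $\Phi$, and this property must be preserved at every point, although the errors are very large near the foci. Two facts resolve this. First, $\Phi$ has a compact base modulo affine functions, so errors that are only weakly small in $v$ are harmless. Second, we give each cloud a small extra defect of the good sign, which decays more slowly than the square of its density. This absorbs its collisions with the rest of the gas.

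It remains to find a global subsolution. Since a subsolution must cool, pressure is of little help in keeping its density finite. We instead turn the gas into finitely many beams with rational velocities. Each beam is a periodic array of small clusters, and the arrays are shifted so that no two clusters ever meet. The same device separates the supports of Mikado flows and intermittent jets in \cite{DaS,BCV}. Run backwards in time, the clusters phase-mix, and the mixed state can be joined to the initial datum. Clustering is a familiar feature of granular gases \cite{GZ}, though the arrangement used here is designed for the proof.

\medskip
\paragraph{\bf Organization.}
Section \ref{sec-iter} states the main iteration and the existence of subsolutions, and derives the main results from them. Section \ref{sec-blocks} constructs the building blocks, and Section \ref{sec-pert} proves the main iteration. The global subsolution is constructed in Section \ref{sec-sub}.

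\medskip
\paragraph{\bf Notations.}
\begin{itemize}
\item $B_L$ is the open ball $\{|v|<L\}$, and $\BB_R(X_0)$ is an open ball in space-time.
\item $\Div$ is the divergence in $X=(X_0,\dots,X_3)$, taken row by row for matrices.
\item $\la D,\phi\ra$ is the integral in $v$ of $\phi$ against a function or a measure $D$.
\item All constants may depend on $e$, and $\beta:=(1+e)/2\in(1/2,1)$.
\end{itemize}

\section{Main iteration}\label{sec-iter}

We first recall the strong form of the collision operator (see \cite{Villani,CHMR}). One has $Q(g,g)=Q^+(g,g)-\nu[g]g$, where $\nu[g](v)=\int|z|g(v_*)\dd v_*$ and
\begin{equation}\label{strong}
Q^+(g,g)(v)=\frac1{2\pi e^2}\int_{\R^3}\!\int_{\mathbb S^2}|z\cdot n|\,g(\tilde v)g(\tilde v_*)\dd n\dd v_*,\qquad
\tilde v=v-\frac\beta e(z\cdot n)n,\quad\tilde v_*=v_*+\frac\beta e(z\cdot n)n.
\end{equation}
The pre-collisional velocities satisfy
\begin{equation}\label{pre}
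|v-p|^2+|v_*-p|^2\leq|\tilde v-p|^2+|\tilde v_*-p|^2\qquad\text{for all }p\in\R^3.
\end{equation}
Hence, if $g$ is continuous and supported in a ball of radius $R$, then $Q(g,g)$ is continuous, is supported in the concentric ball of radius $2R$, and obeys
\begin{equation}\label{Qsup}
|Q(g,g)|\leq CR^4\|g\|_{L^\infty}^2.
\end{equation}

Let $\Sigma(v,v_*)$ be the sphere traced by $v'$ in \eqref{rule}. If $\omega,\omega'$ are orthonormal, the velocities $\omega\pm\beta\omega'$ have length $(1+\beta^2)^{1/2}$. Their sphere has center $\omega+\beta(1-\beta)\omega'$ and radius $\beta^2$, so it reaches a distance at least $1+\beta^2$ from the origin. Rotating and dilating this configuration, we find $\kappa_0>1$ such that
\begin{equation}\label{reach}
\text{each }p\neq0\text{ is the point of largest norm of some }\Sigma(v,v_*)\text{ with }|v|=|v_*|=|p|/\kappa_0.
\end{equation}

The next lemma describes $\Phi$. Its elements are close relatives of the quasiuniformly convex functions of \cite{KM}. Set
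\[
\Phi_1:=\Big\{\phi\in\Phi:\ \phi\geq0,\ \phi(0)=0,\ \max_{|v|\leq1}\phi=1\Big\}.
\]
Note that $|v|^2\in\Phi_1$.

\begin{lemma}\label{lem-cone}
Every $\phi\in\Phi$ is either affine or strictly convex, and is the sum of an affine function and a nonnegative multiple of an element of $\Phi_1$. The set $\Phi_1$ is compact for locally uniform convergence, and there is $k_0$ such that
\begin{equation}\label{growth}
|\phi|+|\nabla\phi|\leq C\la v\ra^{k_0}\quad\text{a.e., for all }\phi\in\Phi_1.
\end{equation}
\end{lemma}

\begin{proof}
The cone $\Phi$ is stable under translation, mollification and addition of affine functions. Let $\phi\in\Phi$ be smooth and let $|\omega|=1$. Sending $z\to0$ along $\omega$ in the inequality $|z|^{-3}\cL\phi\leq0$ gives
\[
\beta\Delta\phi\leq3(2-\beta)\partial_\omega^2\phi.
\]
Summing over an orthonormal basis and using $\beta<1$, we get $\Delta\phi\geq0$, and then $\partial^2_\omega\phi\geq0$. By mollification, all elements of $\Phi$ are convex.

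Now let $\phi\in\Phi$ be nonnegative, and put $M(r)=\max_{|v|\leq r}\phi$. From $\cL\phi\leq0$ we get
\begin{equation}\label{mean}
\fint_{\Sigma(v,v_*)}\phi\leq\phi(v)+\phi(v_*).
\end{equation}
Fix $\kappa_1\in(1,\kappa_0)$ so close to $\kappa_0$ that, in the configuration \eqref{reach}, the point $\kappa_1p/\kappa_0$ lies strictly inside the sphere. Since $\phi$ is subharmonic, the Poisson formula bounds its value at this point by a fixed multiple of its mean on the sphere. Therefore $M(\kappa_1r)\leq CM(r)$ for all $r>0$. It follows that $M(r)\leq Cr^{k_0}M(1)$ for $r\geq1$. After a translation, it also follows that $\phi\equiv0$ if $\phi$ vanishes on a ball.

Subtracting a supporting affine function at the origin now gives the stated decomposition. Convexity gives the gradient bound in \eqref{growth}, and compactness follows from the Arzel\`a--Ascoli theorem. Finally, suppose that $\phi\in\Phi$ is affine on a segment $[v,v_*]$ with $v\neq v_*$. Subtract a supporting affine function at the midpoint, so that $\phi\geq0$ and $\phi(v)=\phi(v_*)=0$. By \eqref{mean} and convexity, $\phi$ vanishes on a ball, hence everywhere.
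\end{proof}

For a function or a signed measure $D$ on $\R^3$ with finite moments, define
\[
|D|_\Phi:=\max_{\phi\in\Phi_1}|\la D,\phi\ra|,\qquad \s(D):=\min_{\phi\in\Phi_1}\la-D,\phi\ra.
\]
Both extrema are attained, by Lemma \ref{lem-cone}. We call $\s(D)$ the \emph{margin} of $D$. The inequality in Definition \ref{def-sub}(iii) says exactly that $\s(D_f(X))>0$. We will often use the bounds
\begin{equation}\label{basic}
\begin{gathered}
\s(D+D')\geq\s(D)+\s(D'),\qquad|\s(D)|\leq|D|_\Phi\leq C\|D\|_{L^1_{k_0}},\\
\|Q(g,h)\|_{L^1_k}\leq C_k\|g\|_{L^1_{k+1}}\|h\|_{L^1_{k+1}}.
\end{gathered}
\end{equation}
In particular, $\s(D_f)$ is continuous on the active set. We also set
\[
\cF:=\Phi_1\cup\{1,v_1,v_2,v_3\}.
\]
This family is uniformly bounded and uniformly Lipschitz on bounded sets.

Fix once and for all $Z=-\Delta\zeta$, where $0\leq\zeta\in C_c^\infty(B_1)$ and $\zeta\not\equiv0$. A convex function that is harmonic on a ball is affine there. So Lemma \ref{lem-cone} gives
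\begin{equation}\label{Z}
\int VZ\dd v=0,\qquad\s(Z)>0.
\end{equation}

We measure the defect of a subsolution and its dissipation by
\[
\cI(f):=\int_0^\infty\!\!\int_{\T^3}\la-D_f,|v|^2\ra\dd X>0,\qquad\cD(f):=\int_0^\infty\!\!\int_{\T^3}d[f]\dd X.
\]
Integrating $\cT f=Q(f,f)+D_f$ against $|v|^2$ shows that the energy of a subsolution is non-increasing and that
\begin{equation}\label{subenergy}
\cD(f)+\cI(f)\leq\cE(0).
\end{equation}
By \eqref{Lbound}, the functions $C\|\nabla^2\phi\|_{L^\infty}|v|^2\pm\phi$ belong to $\Phi$ for a suitable $C$. Hence, for test functions as in \eqref{weak},
\begin{equation}\label{defect-control}
\int_0^\infty\!\!\int_{\T^3}|\la D_f,\phi\ra|\dd X\leq C\|\nabla_v^2\phi\|_{L^\infty}\,\cI(f).
\end{equation}

The main results follow from the next two propositions.

\begin{proposition}[Main iteration]\label{prop-iter}
Let $f$ be a subsolution with active set $U$, and let $\ve>0$. There is a subsolution $\tilde f$ with active set $U$, equal to $f$ for $X$ outside a compact subset of $U$, such that
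\[
\dist(\tilde f,f)\leq\ve,\qquad\cI(\tilde f)\leq\ve.
\]
\end{proposition}

\begin{proposition}[Global subsolution]\label{prop-sub}
Let $f_0$ be as in Theorem \ref{thm-main}, and let $\ve>0$. There is a subsolution with initial datum $f_0$ whose energy satisfies \eqref{small-loss}.
\end{proposition}

\subsection{Proof of Theorem \ref{thm-h}}
We use a Baire category argument, as in \cite{DS1,DS2}. Let $\mathscr Y_0\subset\mathscr X$ be the set of subsolutions with the same active set and the same initial datum as $\bar f$, and let $\mathscr Y$ be its closure. Since $\cI>0$ on $\mathscr Y_0$, Proposition \ref{prop-iter} shows that the complete metric space $\mathscr Y$ has no isolated points.

A convergent sequence in $\mathscr X$ has a subsequence that converges almost everywhere. By Fatou's lemma and \eqref{subenergy}, $\cD$ is therefore lower semicontinuous and bounded on $\mathscr Y$. Its points of continuity form a dense $G_\delta$ set, and this set meets every ball of $\mathscr Y$ in uncountably many points. It suffices to show that each point of continuity $f$ is a weak solution.

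By Proposition \ref{prop-iter}, there are $f_n\in\mathscr Y_0$ with $f_n\to f$ in $\mathscr X$ and almost everywhere, and with $\cI(f_n)\to0$. By continuity, $\cD(f_n)\to\cD(f)$. Scheff\'e's lemma then gives
\[
f_n(v)f_n(v_*)|z|^3\longrightarrow f(v)f(v_*)|z|^3\quad\text{in }L^1((0,\infty)\times\T^3\times\R^6).
\]
By \eqref{Lbound}, the left side of \eqref{weak} for $f_n$ converges to that for $f$. It equals $-\int\la D_{f_n},\phi\ra\dd X$, which tends to zero by \eqref{defect-control}. \hfill$\square$

\subsection{Proof of Theorem \ref{thm-main}}
Apply Proposition \ref{prop-sub} with $\ve/2$, and then apply Theorem \ref{thm-h} to the resulting subsolution. Convergence in $\mathscr X$ implies convergence of the energy uniformly on $[0,\infty)$, which gives the lower bound in \eqref{small-loss}. The upper bound follows from \eqref{energy}. \hfill$\square$

\medskip
\noindent\textbf{Proof of Corollary \ref{cor-Haff}.}
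Conservation of mass and momentum gives $\Theta(t)-\Theta(0)=\cE(t)-\cE(0)$. Take $\ve=(1-\lambda)\Theta(0)$ in Theorem \ref{thm-main}. \hfill$\square$

\section{Building blocks}\label{sec-blocks}

\subsection{Decomposition of the defect}
Fix a radial function $0\leq\omega\in C_c^\infty(\R^3)$, supported in the unit ball, with $\int_\R(\omega*\omega)(t,0,0)\dd t=2$. For $0\leq a\in C_c(\R^3)$, supported in $B_L$ with $L\geq1$, let
\[
W(X,v):=\omega(x-tv)a(v).
\]
Then $\cT W=0$. For $t\neq0$, the function $W(X,\cdot)$ is supported both in $B_L$ and in the ball of radius $1/|t|$ about $x/t$. Hence \eqref{Qsup} yields
\begin{equation}\label{QW}
|Q(W,W)|\leq C\la t\ra^{-4}\mathbf 1_{\{|x-tv|\leq2,\ |v|\leq2L\}}.
\end{equation}
We may thus define the total effect of the collisions in this cloud,
\[
P_a(v):=\int_{\R^4}Q(W,W)(X,v)\dd X.
\]
Since $\int_{\R^4}\omega(x-tv)\omega(x-tv_*)\dd X=2/|z|$, we have
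\begin{equation}\label{Pa}
\la P_a,\phi\ra=\iint a(v)a(v_*)\frac{\cL\phi}{|z|}\dd v\dd v_*.
\end{equation}

\begin{lemma}[Decomposition]\label{lem-geom}
Let $D\in L^1_k(\R^3)$ for all $k$, with $\int VD\dd v=0$ and $\s(D)\geq0$. For every $\ve>0$ there are finitely many $0\leq a_i\in C_c(\R^3)$ such that $|D-\sum_iP_{a_i}|_\Phi\leq\ve$.
\end{lemma}

\begin{proof}
View $D$ and $P_a$ as elements of $C(\Phi_1)$. Since $P_{\lambda a}=\lambda^2P_a$, the finite sums $\sum_iP_{a_i}$ form a convex cone. Suppose that $D$ is not in its closure. By the Hahn--Banach theorem there is a finite signed measure $\pi$ on $\Phi_1$ such that the function $\phi_0:=\int\phi\dd\pi(\phi)$ satisfies
\[
\la P_a,\phi_0\ra\leq0<\la D,\phi_0\ra\qquad\text{for all }a.
\]
By \eqref{growth}, $\phi_0$ is continuous and has polynomial growth. The kernel $\cL\phi_0/|z|$ is continuous and symmetric, and it vanishes on the diagonal. Letting $a$ tend to a sum of two Dirac masses in \eqref{Pa}, we find $\cL\phi_0\leq0$. Thus $\phi_0\in\Phi$, and Lemma \ref{lem-cone} gives $\la D,\phi_0\ra\leq0$. This is a contradiction.
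\end{proof}

\subsection{Focusing clouds}
We now correct a small multiple of $W$ so that its defect has a positive margin. The correction is a first Picard iterate near vacuum, as in \cite{IS}, together with some extra cooling.

\begin{lemma}[Estimates of clouds]\label{lem-cloud}
Let $a$ and $L$ be as above, and let $0<\vartheta<1$. There are constants $\eta,c_*,C_*>0$ and a continuous function $w\geq0$ on $\R^4\times\R^3$, with $\cT w$ continuous and integrable, such that
\begin{gather}
w\leq C_*\la x-tv\ra^{-4}\mathbf 1_{\{|v|\leq3L\}},\qquad\int w\dd v\leq C_*\la X\ra^{-3},\label{w1}\\
\int V\cT w\dd v=0,\qquad\int_{\R^4}\cT w\dd X=\eta^2(P_a+\vartheta Z),\label{w2}\\
\s(D_w(X))\geq c_*\la X\ra^{-5},\qquad\int_{\R^4}|D_w|_\Phi\dd X\leq2\vartheta\eta^2|Z|_\Phi.\label{w3}
\end{gather}
Moreover, $w(t,y+tv,v)$ converges uniformly to continuous functions $w_\pm(y,v)$ as $t\to\pm\infty$.
\end{lemma}

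\begin{proof}
Let $\varkappa(X)$ be the multiple of $\la X\ra^{-5}$ that has integral one over $\R^4$. Set
\[
S:=Q(W,W)+\vartheta\varkappa Z,\qquad h(t,x,v):=\int_{-\infty}^tS(\tau,x-(t-\tau)v,v)\dd\tau,
\]
so that $\cT h=S$. By \eqref{QW},
\[
|S(t,y+tv,v)|\leq C\big(\la t\ra^{-4}\mathbf 1_{\{|y|\leq2\}}+\la(t,y)\ra^{-5}\big)\mathbf 1_{\{|v|\leq2L\}}.
\]
Hence $h$ is continuous, $h(t,y+tv,v)$ has uniform limits as $t\to\pm\infty$, and $|h|\leq C_1\la x-tv\ra^{-4}\mathbf 1_{\{|v|\leq2L\}}$. Choose $\xi\in C_c(B_{3L};[0,1])$ equal to $1$ on $B_{2L}$, and define
\[
w:=\eta W+\eta^2\big(h+C_1\la x-tv\ra^{-4}\xi(v)\big)\geq0.
\]
Then $\cT w=\eta^2S$, which gives \eqref{w2}. Treating the cases $|x|\geq6L|t|$ and $|x|<6L|t|$ separately, we see that
\[
\int_{|v|\leq3L}\la x-tv\ra^{-4}\dd v\leq C\la X\ra^{-3}.
\]
This proves \eqref{w1}. Together with \eqref{basic}, it also shows that for $\eta\leq1$,
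\[
|D_w-\vartheta\eta^2\varkappa Z|_\Phi=|Q(w+\eta W,w-\eta W)|_\Phi\leq C\eta^3\la X\ra^{-6},
\]
where $C$ is independent of $\eta$. By \eqref{Z}, we can fix $\eta$ so small that the right side is at most $\frac12\vartheta\eta^2\varkappa\,\s(Z)$. Then \eqref{w3} follows.
\end{proof}

The cloud will be cut off far from its focus. Fix $\chi\in C_c^\infty(\BB_1(0);[0,1])$ equal to $1$ on $\BB_{1/2}(0)$. The error made by the cut-off at scale $R$ is described by
\[
H_R^\phi(Y):=R^3\int V\cdot\nabla\chi(Y)\,w(RY,v)\phi(v)\dd v,\qquad Y\in\R^4,\quad\phi\in\cF.
\]

\begin{lemma}\label{lem-cut}
As $R\to\infty$, $H^\phi_R$ converges to a function $H^\phi$, uniformly in $Y\in\R^4$ and $\phi\in\cF$. The functions $H^\phi$ are uniformly bounded, equicontinuous and supported in $\BB_1(0)$, and
\begin{equation}\label{intH}
\int_{\R^4}H^\phi\dd Y=-\eta^2\la P_a+\vartheta Z,\phi\ra.
\end{equation}
\end{lemma}

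\begin{proof}
Only the points $Y=(t,x)$ with $1/2\leq|Y|\leq1$ matter. If $|t|\leq1/(24L)$, then $|x-tv|\geq1/3$ for $|v|\leq3L$, and \eqref{w1} gives $H^\phi_R=O(R^{-1})$. If $|t|\geq1/(24L)$, substitute $v=(x-y/R)/t$ to obtain
\[
H_R^\phi(Y)=|t|^{-3}\int V\cdot\nabla\chi(Y)\,w(Rt,y+Rtv,v)\,\phi(v)\dd y.
\]
The integrand is dominated by $C\la y\ra^{-4}$, and $w_\pm$ are uniformly continuous. So $H_R^\phi$ converges uniformly to
\[
H^\phi(Y):=|t|^{-3}\Big(V\cdot\nabla\chi(Y)\,\phi(v)\int w_{\pm}(y,v)\dd y\Big)\Big|_{v=x/t},\qquad\pm t>0.
\]
This expression vanishes for $0<|t|\leq1/(24L)$, and we extend it by zero to $t=0$. Boundedness and equicontinuity follow from the formula. Finally, integration by parts gives
\[
\int H_R^\phi\dd Y=-\int\chi(X/R)\la\cT w,\phi\ra\dd X,
\]
and \eqref{intH} follows from \eqref{w2}.
\end{proof}

\subsection{Conservation corrector}
Cut-offs destroy the local conservation of mass and momentum. The next lemma restores it without loss of derivatives. Given an open ball $B\subset\R^3$, fix $\psi\in C_c^\infty(B;\R^4)$ and $\Psi\in C_c^\infty(B;\R^{4\times4})$ such that
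\[
\int V\otimes\psi\dd v=\mathrm{Id},\qquad\int V\otimes V\,(A:\Psi)\dd v=A\quad\text{for all symmetric }A.
\]
This is possible because the monomials of degree at most two are linearly independent on $B$.

\begin{lemma}\label{lem-corr}
\begin{enumerate}[(i)]
\item There is $C_B>1$ with the following property. Let $\mu\in C_c(\BB_R(X_*);\R^4)$ be the divergence of a compactly supported symmetric matrix field on $\R^4$. Then there is a function $c$ with $c,\cT c\in C_c(\BB_{C_BR}(X_*)\times B)$ and
\[
\int V\cT c\dd v=\mu,\qquad|c|+|\cT c|\leq C(B,R)\|\mu\|_{L^\infty}.
\]
\item Let $0<\ell<t_0/4$. Let $\mu\in C([t_0-\ell,t_0]\times\T^3;\R^4)$ have zero integral, and extend it by zero to earlier times. Then there is a continuous function $c$ on $[0,t_0]\times\T^3\times\R^3$, vanishing for $v\notin B$ and near $t=0$, such that $\cT c-\psi\cdot\mu$ is continuous and
\[
\int V\cT c\dd v=\mu,\qquad|c|\leq C\min\{\ell,t_0-t\}\|\mu\|_{L^\infty},\qquad|\cT c-\psi\cdot\mu|\leq C\ell\|\mu\|_{L^\infty}.
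\]
Here $C$ depends only on $B$ and $t_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (i), put $\ell=2R$ and $t_0=10R$, and translate time so that $\mu$ is supported in $t_0-\ell<t<t_0$. In both cases let
\[
c^0(t,x,v):=-\psi(v)\cdot\int_t^{t_0}\mu(\tau,x+(\tau-t)v)\dd\tau,
\]
so that $\cT c^0=\psi\cdot\mu$. Let $\xi(t)$ be smooth, equal to $0$ for $t\leq t_0/4$ and to $1$ for $t\geq t_0/2$. Set $\tilde\mu:=\xi'\int Vc^0\dd v$. Then
\begin{equation}\label{divc}
\Div\int V\otimes V\,\xi c^0\dd v=\int V\cT(\xi c^0)\dd v=\mu+\tilde\mu.
\end{equation}
In the integral defining $\tilde\mu$, only times with $\tau-t\geq t_0/4$ contribute. The substitution $y=x+(\tau-t)v$ moves all dependence on $(t,x)$ into smooth factors. Hence $\tilde\mu$ is smooth and
\[
\|\tilde\mu\|_{C^2}\leq C\ell\|\mu\|_{L^\infty}.
\]
By \eqref{divc}, $\int\tilde\mu\dd X=0$. In case (i), \eqref{divc} also shows that $\int X_j\tilde\mu_i\dd X$ is symmetric in $i,j$.

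We next write $\tilde\mu=\Div A$ with $A$ symmetric and compactly supported. We use Belinfante's symmetrization \cite{Bel}; see also \cite{IO}. Let $\mathcal O$ be the product of $(0,3t_0/4)$ with $\T^3$ in case (ii), and with a cube in case (i). The side of the cube is a multiple of $R$, depending on $B$, chosen so that $\supp\tilde\mu\subset\mathcal O$. Integration in one variable at a time gives a linear right inverse $\mathcal B$ of $\Div$. It maps the mean-zero functions in $C_c^\infty(\mathcal O)$ to $C_c^\infty(\mathcal O;\R^4)$ and is bounded for the $C^2$ norm.

Put $M_{ij}=(\mathcal B\tilde\mu_i)_j$. In case (i), $\int M_{ij}\dd X=-\int X_j\tilde\mu_i\dd X$ is symmetric. In case (ii), we make it symmetric by adding to each $M_{ij}$ with $i<j$ a multiple of a fixed bump function of $t$. This does not change $\Div M$, because $j\geq1$. Now set
\[
\Xi_{ijk}:=\tfrac12\big(\mathcal B(M_{ij}-M_{ji})\big)_k,\qquad A_{ij}:=\tfrac12(M_{ij}+M_{ji})+\sum_k\partial_k(\Xi_{ikj}+\Xi_{jki}).
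\]
The matrix $A$ is symmetric, and $\|A\|_{C^1}\leq C\ell\|\mu\|_{L^\infty}$. Since $\Xi$ is antisymmetric in its first two indices, $\Div A=\Div M=\tilde\mu$. Therefore $\int V\cT(A:\Psi)\dd v=\tilde\mu$, and the function $c:=\xi c^0-A:\Psi$ has all the required properties.
\end{proof}

\section{Perturbations and the new defect}\label{sec-pert}

We first show how to remove a single term $\theta^2P_a$ from the defect. Balls of radius less than $1/4$ in $(0,\infty)\times\T^3$ are identified with balls in $\R^4$.

\begin{proposition}\label{prop-step}
Let $f\geq0$ be regular, and let $B\subset\R^3$ be an open ball. Let $K=\overline{\BB_{C_BR}(X_*)}\subset(0,\infty)\times\T^3$ with $C_BR<1/4$, and assume that $f>0$ on $K\times\overline B$. Let $0\leq\theta\in C_c(\BB_R(X_*))$, $0\leq a\in C_c(\R^3)$ and $\ve>0$.

Then there is a regular function $\tilde f\geq f/2$ with $\dist(\tilde f,f)\leq\ve$, such that $\tilde f-f$ and $\cT(\tilde f-f)$ are continuous with compact support in $K\times\R^3$, and such that $E:=D_{\tilde f}-D_f+\theta^2P_a$ satisfies
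\begin{equation}\label{E}
\int VE\dd v=0,\qquad\s(E(X))\geq-\ve\ \text{ for all }X,\qquad\int_K|E|_\Phi\dd X\leq\ve.
\end{equation}
\end{proposition}

The proof uses three parameters, chosen in this order: a small $\vartheta>0$, a large integer $N$, and a small $\delta>0$. Let $w$ and $\eta$ be given by Lemma \ref{lem-cloud} for this $\vartheta$. Constants denoted by $C$ are independent of all three parameters. Constants $C_*$ and $c_*$ may depend on $\vartheta$ and $N$, but not on $\delta$.

\subsection{Construction of the perturbation}\mbox{}

\medskip
\paragraph{\bf $\bullet$ Principal part.}
For $j\in\Z^4$, set
\[
X^j:=\delta j,\qquad r_j:=\theta(X^j)\frac{\delta^2}{\eta},\qquad s:=N\delta,\qquad\chi_j(X):=\chi\Big(\frac{X-X^j}{s}\Big).
\]
If $r_j>0$, let
\[
\hat w_j(X,v):=\frac1{r_j}w\Big(\frac{X-X^j}{r_j},v\Big),\qquad G_j:=D_{\hat w_j}=\frac1{r_j^2}D_w\Big(\frac{X-X^j}{r_j},v\Big).
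\]
If $r_j=0$, let $\hat w_j=G_j=0$. The principal part is
\[
w^{(p)}:=\sum_jw_j\geq0,\qquad w_j:=\chi_j\hat w_j.
\]
For small $\delta$, it is supported in a compact subset of $\BB_R(X_*)\times\overline{B_{3L}}$. At most $C\delta^{-4}$ terms of the sum are nonzero. At most $C_*\delta^{-3}$ of them are nonzero at a given time, and at most $CN^4$ at a given point $X$. We have
\begin{equation}\label{Dwj}
\cT w_j-Q(w_j,w_j)=\chi_jG_j+\chi_j(1-\chi_j)Q(\hat w_j,\hat w_j)+(\cT\chi_j)\hat w_j.
\end{equation}

The last terms in \eqref{Dwj} produce the desired change of the defect. Let $J:=\sum_j(\cT\chi_j)\hat w_j$. Since $r_j^2/s^4=\theta(X^j)^2\eta^{-2}N^{-4}$, we have for $\phi\in\cF$
\[
\la J(X),\phi\ra=\frac1{\eta^2N^4}\sum_{r_j>0}\theta(X^j)^2H^\phi_{s/r_j}\Big(\frac{X-X^j}{s}\Big).
\]
For fixed $N$ and $\delta\to0$, we have $s\to0$ and $\min_js/r_j\to\infty$. By Lemma \ref{lem-cut} and the uniform continuity of $\theta$, the difference between $\la J(X),\phi\ra$ and
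\[
\frac{\theta(X)^2}{\eta^2}\cdot\frac1{N^4}\sum_{j\in\Z^4}H^\phi\Big(\frac Xs-\frac jN\Big)
\]
tends to zero, uniformly in $X$ and $\phi$. The last factor is a Riemann sum of mesh $1/N$. By equicontinuity, it tends to the integral \eqref{intH} as $N\to\infty$, uniformly in $\phi$ and in the shift $X/s$. We can therefore fix $N$ so that, for all sufficiently small $\delta$,
\begin{equation}\label{J}
\sup_X\ \sup_{\phi\in\cF}\big|\la J+\theta^2(P_a+\vartheta Z),\phi\ra\big|\leq\vartheta.
\end{equation}

\medskip
\paragraph{\bf $\bullet$ Corrector.}
By \eqref{w2},
\[
\mu:=-\Div\int V\otimes V\,w^{(p)}\dd v=-\int V\cT w^{(p)}\dd v=-\int VJ\dd v.
\]
The functions $P_a$ and $Z$ have zero mass and momentum, so \eqref{J} gives $|\mu|\leq C\vartheta$. Lemma \ref{lem-corr}(i) provides a corrector $c$ with
\begin{equation}\label{c}
\int V\cT(w^{(p)}+c)\dd v=0,\qquad|c|+|\cT c|\leq C\vartheta.
\end{equation}
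We define
\[
\tilde f:=f+w^{(p)}+c.
\]
Since $f$ has a positive minimum on $K\times\overline B$, we have $\tilde f\geq f/2$ for small $\vartheta$. The first identity in \eqref{E} follows from \eqref{c}.

\subsection{Verification of the estimates}\mbox{}

\medskip
\paragraph{\bf Size of the perturbation.}
Let $1\leq p<3/2$. By \eqref{w1}, $\|w_j(t)\|_{L^p}^p\leq C_*r_j^{3-p}\leq C_*\delta^{6-2p}$. The overlap of the clouds is bounded independently of $\delta$, so
\[
\sup_t\|w^{(p)}(t)\|^p_{L^p}\leq C_*\delta^{3-2p}\longrightarrow0\qquad\text{as }\delta\to0.
\]
The velocity supports of $w^{(p)}$ and $c$ lie in a fixed ball. With \eqref{c}, we obtain $\dist(\tilde f,f)\leq\ve$ when first $\vartheta$ and then $\delta$ are small.

\medskip
\paragraph{\bf Decomposition of the error.}
By \eqref{Dwj}, $E=E_{cut}+E_{corr}+E_{cool}+E_{int}$, where
\begin{gather*}
E_{cut}:=J+\theta^2P_a,\qquad E_{corr}:=\cT c-Q(2f+c,c),\qquad E_{cool}:=\sum_j\chi_jG_j,\\
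E_{int}:=\sum_j\chi_j(1-\chi_j)Q(\hat w_j,\hat w_j)-2Q(f+c,w^{(p)})-\sum_{i\neq j}Q(w_i,w_j).
\end{gather*}
All four terms vanish for $X\notin K$. From \eqref{basic}, \eqref{J} and \eqref{c},
\begin{equation}\label{E1}
|E_{cut}|_\Phi+|E_{corr}|_\Phi\leq C\vartheta.
\end{equation}

\medskip
\paragraph{\bf Lower bound for the margin.}
By \eqref{w1},
\begin{equation}\label{dens}
\int\hat w_j\dd v\leq\frac{C_*r_j^2}{(r_j+|X-X^j|)^3}.
\end{equation}
This is at most $C_*\delta$ when $|X-X^j|\geq\delta/2$. Fix $X$, let $X^m$ be a nearest lattice point, and put $\rho(X):=\int w_m(X,v)\dd v$. We have $|X-X^j|\geq\delta/2$ for all $j\neq m$, and also whenever $\chi_j(1-\chi_j)\neq0$. Hence \eqref{basic} gives
\begin{equation}\label{Eint}
|E_{int}(X)|_\Phi\leq C_*(\rho(X)+\delta).
\end{equation}
On the other hand, every $G_j$ has a nonnegative margin. If $r_m>0$, then \eqref{w3}, \eqref{dens} and the inequality $\chi_m\geq\chi_m^{5/3}$ give
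\[
\s(E_{cool})\geq\frac{c_*\chi_mr_m^3}{(r_m+|X-X^m|)^5}\geq c_*r_m^{-1/3}\rho^{5/3}\geq c_*\delta^{-2/3}\rho^{5/3}.
\]
If $r_m=0$, then $\rho=0$ and the final bound holds trivially. Writing $\rho=\delta q$, we obtain
\[
\s(E_{cool}+E_{int})\geq\delta\inf_{q\geq0}\big(c_*q^{5/3}-C_*q-C_*\big)\geq-C_*\delta.
\]
Together with \eqref{E1}, this yields
\begin{equation}\label{E2}
\s(E)\geq-C\vartheta-C_*\delta.
\end{equation}

\medskip
\paragraph{\bf Integral estimate.}
By \eqref{w3} and scaling,
\[
\int|E_{cool}|_\Phi\dd X\leq2\vartheta\eta^2|Z|_\Phi\sum_jr_j^2=2\vartheta|Z|_\Phi\sum_j\theta(X^j)^2\delta^4\leq C\vartheta.
\]
By \eqref{dens}, $\int\rho\dd X\leq C_*\sum_jr_j^2s\leq C_*\delta$. Using \eqref{E1} and \eqref{Eint}, we conclude that
\begin{equation}\label{E3}
\int_K|E|_\Phi\dd X\leq C\vartheta+C_*\delta.
\end{equation}
Taking first $\vartheta$ and then $\delta$ small in \eqref{E2} and \eqref{E3} proves Proposition \ref{prop-step}. \hfill$\square$

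\subsection{Proof of Proposition \ref{prop-iter}}
Write $D=D_f$. Since $\cI(f)<\infty$, there is $\xi\in C_c(U)$ with $0\leq\xi<1$ and
\[
\int(1-\xi)\la-D,|v|^2\ra\dd X\leq\ve/3.
\]
Let $K_0\subset U$ be a compact neighborhood of $\supp\xi$. Choose $\gamma>0$ such that $\s((1-\xi)D)\geq3\gamma$ on $K_0$ and $\gamma|K_0|\leq\ve/3$.

Let $X_*\in\supp\xi$. Since $f(X_*,\cdot)\not\equiv0$, there are $B$ and $R$ that satisfy the hypotheses of Proposition \ref{prop-step}, with $K\subset K_0$ and $|D-D(X_*)|_\Phi\leq\gamma/2$ on $K$. Cover $\supp\xi$ by finitely many of the balls $\BB_R(X_*)$. By a partition of unity, $\xi$ is a sum of squares of nonnegative continuous functions, each compactly supported in one of these balls. Approximate each $D(X_*)$ to within $\gamma/2$ by Lemma \ref{lem-geom}. After relabeling, we obtain pairs $(\theta_l,a_l)$, $1\leq l\leq M$, such that
\[
E_0:=\xi D-\sum_{l=1}^M\theta_l^2P_{a_l}\qquad\text{satisfies}\qquad|E_0|_\Phi\leq\gamma\,\mathbf 1_{K_0}.
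\]

Apply Proposition \ref{prop-step} to these pairs one after another, each time with tolerance $\min\{\gamma,\ve/3\}/M$. The positivity hypothesis persists, because each step reduces the function by at most a factor of two. The final function $\tilde f$ equals $f$ outside $K_0$, satisfies $\tilde f\geq2^{-M}f$ and $\dist(\tilde f,f)\leq\ve$, and has the defect
\[
D_{\tilde f}=(1-\xi)D+E_0+\sum_{l=1}^ME_l,
\]
where $E_l$ is the error of the $l$-th step. This defect is continuous on $U$ and has zero mass and momentum. By \eqref{basic} and \eqref{E}, its margin is at least $\gamma$ on $K_0$. Thus $\tilde f$ is a subsolution with active set $U$. Since $|v|^2\in\Phi_1$, each of the three parts of the defect contributes at most $\ve/3$ to $\cI(\tilde f)$. \hfill$\square$

\section{Construction of the global subsolution}\label{sec-sub}

This section proves Proposition \ref{prop-sub}.

\subsection{Filling the vacuum}
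We first reduce case (a) of Theorem \ref{thm-main} to case (b). The positivity argument is a qualitative form of the classical spreading argument; see \cite{Mouhot}.

\begin{lemma}\label{lem-local}
In case (a), there are $t_1>0$ and a regular solution $f$ of \eqref{IB} on $[0,t_1]$ such that $f>0$ for $0<t\leq t_1$.
\end{lemma}

\begin{proof}
Let $t_1\leq\min\{1,\alpha/2\}$, and use the norm $\|g\|=\sup\exp((\alpha-t)|v|^2)|g|$ on continuous functions on $[0,t_1]\times\T^3\times\R^3$. By \eqref{strong} and \eqref{pre},
\[
|Q^+(g,h)|+|\nu[g]h|\leq C\la v\ra\exp(-(\alpha-t)|v|^2)\|g\|\|h\|.
\]
Also $\int_0^t\la v\ra\exp(-(t-\tau)|v|^2)\dd\tau\leq C\sqrt t$. For $g\geq0$, solve $\cT f+\nu[g]f=Q^+(g,g)$ with $f(0)=f_0$ along characteristics. For small $t_1$, these estimates show that $g\mapsto f$ is a contraction of the set of nonnegative $g$ with $\|g\|\leq2\sup\exp(\alpha|v|^2)f_0$. Its fixed point is a nonnegative regular solution.

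By Duhamel's formula, positivity of $f$ propagates forward along characteristics. Since $Q^+(f,f)$ is continuous, the same formula shows that $f>0$ wherever $t>0$ and $Q^+(f,f)>0$. Suppose that $t>0$ and that $f(t,x,\cdot)>0$ on an open ball. By \eqref{strong}, \eqref{reach} and translation in $v$, it is then positive on the concentric ball that is $\kappa_0$ times larger. By iteration, it is positive on $\R^3$.

Now fix $(t,x)$ with $t>0$. As $f_0\not\equiv0$, there is $x'$ with $f(t/2,x',\cdot)\not\equiv0$, so $f(t/2,x',\cdot)>0$ on $\R^3$. Some characteristic joins $(t/2,x')$ to $(t,x)$. Hence $f(t,x,\cdot)\not\equiv0$, and so $f(t,x,\cdot)>0$ on $\R^3$.
\end{proof}

In case (a) we follow this solution, whose defect is zero, for a time so short that the loss of energy is as small as we wish. We then restart from a datum of type (b). From now on, we therefore assume (b).

\subsection{Initial cooling and choice of beams}
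Let
\[
f^1(t,x,v):=f_0(x-tv,v)+\Lambda tZ(v),\qquad0\leq t\leq t_0.
\]
By \eqref{basic} and \eqref{Z}, we can choose $\Lambda$ so that $\Lambda\s(Z)\geq1+|Q(h,h)|_\Phi$ for all $h$ with $0\leq h\leq2\sup_xf_0(x,\cdot)$. Let $c_0:=\frac12\min_{\T^3\times\overline{B_1}}f_0$. Choose $t_0$ so small that $\Lambda t_0|Z|\leq c_0$ and that $f^1$ loses at most $\ve/2$ of its energy on $[0,t_0]$. Then
\begin{equation}\label{f1}
f^1>0,\qquad f^1\geq c_0\ \text{ for }v\in B_1,\qquad\int V\cT f^1\dd v=0,\qquad\s(D_{f^1})\geq1.
\end{equation}
Put $g_1:=f^1(t_0)$.

\begin{lemma}\label{lem-beams}
There are $\gamma>0$, finitely many distinct velocities $v^k\in\mathbb Q^3$, and continuous functions $\rho_k\geq0$ on $\T^3$, such that $g_2(x):=\sum_k\rho_k(x)\delta_{v^k}$ satisfies
\[
\la g_2-g_1,V\ra=0\ \text{ and }\ \s(g_2-g_1)\geq2\gamma\quad\text{on }\T^3,\qquad\int_{\T^3}\la g_1-g_2,|v|^2\ra\dd x\leq\ve/2.
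\]
\end{lemma}

\begin{proof}
Let $\rho>0$ and $u$ be the density and the mean velocity of $g_1$. For $0<q<1$, let $g'$ be the image of the measure $g_1(x,v)\dd v$ under the map $v\mapsto u+q(v-u)$. It has the same mass and momentum as $g_1$. For $\phi\in\Phi_1$, convexity and the strict form of Jensen's inequality give
\[
\la g_1-g',\phi\ra\geq(1-q)\big(\la g_1,\phi\ra-\rho\,\phi(u)\big)>0.
\]
By compactness of $\T^3\times\Phi_1$, the margin $\s(g'-g_1)$ is bounded below by a positive constant. Fix $q$ so close to $1$ that the loss of energy, which is $(1-q^2)\iint g_1|v-u|^2$, is less than $\ve/2$.

Now replace the map by the bounded map
\[
\pi_x(v):=u+q\big(v\mathbf 1_{\{|v|\leq R\}}-u_R\big),\qquad\rho u_R:=\int_{|v|\leq R}vg_1\dd v.
\]
Let $\lambda_k$ be the trilinear hat functions of the grid $\{v^k\}=n^{-1}\Z^3$, and set $\rho_k(x):=\int\lambda_k(\pi_x(v))g_1(x,v)\dd v$. These functions are continuous, and only finitely many are nonzero. Mass and momentum are unchanged, since $\sum_k\lambda_k(v)(1,v^k)=(1,v)$. By \eqref{growth}, $\sup_x|g_2-g'|_\Phi$ is as small as we wish when first $R$ and then $n$ are large. The lemma follows.
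\end{proof}

For $k\neq l$, the line $\R(v^k-v^l)$ projects to a closed curve in $\T^3$. Choosing points one at a time outside finitely many closed curves, we find $y^k\in\R^3$ and $0<a_0<1/4$ such that
\begin{equation}\label{apart}
|y^k-y^l+\tau(v^k-v^l)-j|>4a_0\qquad\text{for all }k\neq l,\ \tau\in\R,\ j\in\Z^3.
\end{equation}
We remain free to decrease $a_0$.

\subsection{Clusters that never meet}
We use the local alignment operator, familiar from flocking models \cite{KMT},
\[
\cA(g):=\dv_v\Big(g(v)\int(v-v_*)g(v_*)\dd v_*\Big).
\]
It satisfies $\int V\cA(g)\dd v=0$, and it dominates the collisions in the following sense.

\begin{lemma}\label{lem-align}
Let $0\leq g\in C_c^1(\R^3)$ with $g\not\equiv0$, and let $\kappa>\operatorname{diam}\supp g$. Then $\s(\kappa\cA(g)-Q(g,g))>0$.
\end{lemma}

\begin{proof}
Let $\phi\in\Phi_1$. By strict convexity,
\[
\la-\cA(g),\phi\ra=\frac12\iint g(v)g(v_*)\,z\cdot(\nabla\phi(v)-\nabla\phi(v_*))\dd v\dd v_*>0.
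\]
Suppose that $\phi$ is differentiable at $v$ and $v_*$, and let $\hat\phi\geq0$ be $\phi$ minus its tangent plane at $v_*$. Then
\[
-\cL\phi=-\cL\hat\phi\leq|z|\hat\phi(v)\leq|z|\,z\cdot(\nabla\phi(v)-\nabla\phi(v_*)).
\]
Hence $\la-Q(g,g),\phi\ra\leq(\operatorname{diam}\supp g)\la-\cA(g),\phi\ra$, and the claim follows.
\end{proof}

A single cluster is an affine flow, in the spirit of the gas clouds of \cite{Dyson}. We work in variables $(\tau,y,v)$, in which $\cT=\partial_\tau+v\cdot\nabla_y$. For $\tau\geq0$, let
\[
\sa(\tau):=a_0(1+\exp(-\tau)),\qquad\sbb:=(\sa\ddot\sa)^{1/2},\qquad\lambda:=-\frac{\dot\sa}{\sa}-\frac{\dot\sbb}{\sbb}\geq\frac12,
\]
and
\[
\Gamma(\tau,y,v):=(\sa\sbb)^{-3}\varphi\big(|Y_1|^2+|Y_2|^2\big),\qquad Y_1:=\frac y\sa,\qquad Y_2:=\frac{v-\dot\sa y/\sa}{\sbb}.
\]
Here $0\leq\varphi\in C_c^\infty([0,1))$ is normalized so that $\Gamma$ has unit mass. Along the flow $\dot y=v$, $\dot v=-\lambda(v-\dot\sa y/\sa)$, one computes
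\[
\dot Y_1=\frac\sbb\sa Y_2,\qquad\dot Y_2=-\frac\sbb\sa Y_1.
\]
So $|Y_1|^2+|Y_2|^2$ is constant. The vector field of this flow has divergence $-3\lambda$, and therefore
\begin{equation}\label{Gamma}
\cT\Gamma=\lambda\dv_v\big((v-\dot\sa y/\sa)\Gamma\big).
\end{equation}
The mean velocity of $\Gamma$ at $(\tau,y)$ is $\dot\sa y/\sa$, and its density is at most $Ca_0^{-3}$. It is supported in $|y|\leq2a_0$, $|v|\leq3a_0\exp(-\tau/2)$.

The function $\bar\Gamma(v):=\int\Gamma(0,y,v)\dd y$ is an even probability density. Put $g_3(x,v):=\sum_k\rho_k(x)\bar\Gamma(v-v^k)$. By \eqref{growth}, $|g_3-g_2|_\Phi\leq Ca_0$. We fix $a_0$ so small that
\begin{equation}\label{g3}
\la g_3-g_1,V\ra=0,\qquad\s(g_3-g_1)\geq\gamma\quad\text{on }\T^3.
\end{equation}

Two parameters remain: a large time $T$, and then a small length $\ell$ with $1/\ell\in\mathbb N$. From now on, $C$ is independent of $T$ and $\ell$, and $C_T$ is independent of $\ell$. The symbol $o(1)$ denotes a quantity that tends to zero uniformly as $\ell\to0$ with $T$ fixed.

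Let $m_{kj}$ be the mean of $\rho_k$ over the cube $\ell(j+[0,1)^3)$, for $j\in\Z^3$. For $\tau\geq0$, define
\begin{equation}\label{F}
F(\tau,y,v):=\sum_k\sum_{j\in\Z^3}m_{kj}\,\Gamma(\tau,y-j-y^k-\tau v^k,v-v^k).
\end{equation}
This function is $\ell^{-1}\Z^3$-periodic in $y$. It is supported in $|v|\leq L:=1+\max_k|v^k|$. By \eqref{apart}, at most one term is nonzero at each $(\tau,y)$. Thus $\rho_F:=\int F\dd v\leq C$, and \eqref{Gamma} gives
\begin{equation}\label{Fplus}
\cT F=\frac\lambda{\rho_F}\cA(F)\quad\text{where }\rho_F>0,\qquad\cT F=0\quad\text{where }\rho_F=0,\qquad\tau>0.
\end{equation}

\subsection{Backward phase mixing}
We next extend $F$ to negative times. Put $\kappa:=2L+3$.

\begin{lemma}\label{lem-back}
For fixed $T\geq1$ and small $\ell$, there is a periodic $C^1$ solution $F\geq0$ of
\begin{equation}\label{Fminus}
\cT F=\kappa\ell\,\cA(F),\qquad-T-1\leq\tau\leq0,
\end{equation}
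with $F(0)$ given by \eqref{F}. It is supported in $|v|\leq L+1$ and satisfies $\|F\|_{C^1}\leq C_T$. Moreover, for $-T-1\leq\tau\leq-T$, $y\in\R^3$ and $\phi\in\cF$,
\begin{equation}\label{mix}
|\la F(\tau,y,\cdot)-g_3(\ell y,\cdot),\phi\ra|\leq C/T+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Let $F^0(\tau,y,v):=F(0,y-\tau v,v)$. On the given interval, $\|F^0(\tau)\|_{C^2_{y,v}}\leq M-1$ for some $M$ depending on $T$ but not on $\ell$. Consider the class of continuous periodic functions $\tilde F\geq0$ that are supported in $|v|\leq L+1$ and satisfy $\sup_\tau\|\tilde F(\tau)\|_{C^2_{y,v}}\leq M$. Given $\tilde F$ in this class, solve the linear equation
\[
\cT F=\kappa\ell\dv_v\Big(F\int(v-v_*)\tilde F(v_*)\dd v_*\Big)
\]
backwards from $F(0)$ by characteristics. On bounded sets of velocities, the characteristic flow differs from the free flow by at most $C_T\ell$ in $C^2$. The coefficient of the zeroth order term is also at most $C_T\ell$ in $C^2$. Hence, for small $\ell$, the solution belongs to the same class and
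\begin{equation}\label{FF0}
\sup_\tau\|F(\tau)-F^0(\tau)\|_{C^2_{y,v}}\leq C_T\ell.
\end{equation}
The difference of two such solutions solves a linear transport equation whose source is bounded by $C_T\ell\|\tilde F_1-\tilde F_2\|_{L^\infty}$. So the iterates starting from $F^0$ converge uniformly, and by interpolation in $C^1_{y,v}$. The limit is a $C^1$ solution of \eqref{Fminus}, and $|F-F^0|\leq C_T\ell$ by \eqref{FF0}.

It suffices to prove \eqref{mix} for $F^0$. The indices $j$ that contribute at $(\tau,y)$ satisfy $|j-y|\leq C_T$, so $m_{kj}=\rho_k(\ell y)+o(1)$. Therefore
\[
F^0(\tau,y,v)=\sum_k\rho_k(\ell y)\,\Gamma^{per}(y-y^k-\tau v,v-v^k)+o(1),\qquad\Gamma^{per}(y,v):=\sum_{j\in\Z^3}\Gamma(0,y-j,v).
\]
Expand the smooth function $\Gamma^{per}$ in a Fourier series in $y$. The zero mode is $\bar\Gamma$, and it gives $g_3(\ell y,\cdot)$. In every other mode, integrate by parts once in $v$, using the uniform Lipschitz bound on $\cF$. These modes contribute at most $C/|\tau|$ in total.
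\end{proof}

Return to the original variables by setting
\[
f^2(t,x,v):=F\Big(\frac{t-t_0}{\ell}-T,\ \frac x\ell,\ v\Big),\qquad t\geq t_0-\ell.
\]
For small $\ell$ we have $\lambda/(\ell\rho_F)\geq\kappa$. By \eqref{Fplus}, \eqref{Fminus} and Lemma \ref{lem-align}, the following holds for $t\neq t_0+\ell T$:
\begin{equation}\label{f2}
\int V\cT f^2\dd v=0,\qquad\s(D_{f^2})>0\ \text{ where }\int f^2\dd v>0,\qquad D_{f^2}=0\ \text{ elsewhere}.
\end{equation}
By the choice of $m_{kj}$, the total mass and momentum of $f^2$ equal those of $g_2$, and hence those of $f^1$. As $t\to\infty$, the energy of $f^2$ tends to
\begin{equation}\label{final}
\int_{\T^3}\la g_2,|v|^2\ra\dd x\geq\cE(0)-\ve.
\end{equation}

\subsection{Gluing and proof of Proposition \ref{prop-sub}}
On the interval $I:=[t_0-\ell,t_0]$ we have $\sup_x\|f^1(t,x)-g_1(x)\|_{L^1_k}=o(1)$ for each $k$. So \eqref{g3} and \eqref{mix} give
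\begin{equation}\label{compare}
|\la f^2-f^1,V\ra|\leq C/T+o(1),\qquad\s(f^2-f^1)\geq\gamma-C/T-o(1)\qquad\text{on }I\times\T^3.
\end{equation}
Let $\mu:=\ell^{-1}\mathbf 1_I\la f^1-f^2,V\ra$. It has zero integral, and
\begin{equation}\label{mu}
\ell\|\mu\|_{L^\infty}\leq C/T+o(1).
\end{equation}
Let $c$ be given by Lemma \ref{lem-corr}(ii) with $B=B_1$. With $\xi(t):=\min\{1,(t_0-t)/\ell\}$, define
\[
f:=\begin{cases}f^1+c,&0\leq t\leq t_0-\ell,\\ \xi f^1+(1-\xi)f^2+c,&t\in I,\\ f^2,&t\geq t_0.\end{cases}
\]
This function is regular and $f(0)=f_0$. By the choice of $\mu$, we have $\int V\cT f\dd v=0$. We verify the remaining conditions when first $T$ is large and then $\ell$ is small.

\medskip
\paragraph{\bf Positivity.}
The corrector is supported in $v\in B_1$ and obeys $|c|\leq C\xi\ell\|\mu\|_{L^\infty}\leq\xi c_0/2$. By \eqref{f1}, $f\geq\xi f^1/2>0$ for $t<t_0$.

\medskip
\paragraph{\bf Margin for $0<t<t_0-\ell$.}
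Here $|c|+|\cT c|\leq C\ell\|\mu\|_{L^\infty}$. By \eqref{basic}, \eqref{f1} and \eqref{mu},
\[
\s(D_f)\geq1-C/T-o(1)>0.
\]

\medskip
\paragraph{\bf Margin for $t_0-\ell<t<t_0$.}
We have
\[
\ell D_f=(f^2-f^1)+\ell\,\psi\cdot\mu+\ell\big[\xi\cT f^1+(1-\xi)\kappa\cA(f^2)+(\cT c-\psi\cdot\mu)-Q(f,f)\big].
\]
By Lemmas \ref{lem-corr} and \ref{lem-back}, the bracket is bounded by $C_T$ in $|\cdot|_\Phi$. Hence \eqref{compare} and \eqref{mu} give
\[
\s(\ell D_f)\geq\gamma-C/T-o(1)>0.
\]

\medskip
For $t>t_0$ we use \eqref{f2}. The defect is continuous away from the three times $t_0-\ell$, $t_0$ and $t_0+\ell T$. We conclude that $f$ is a subsolution with active set
\[
U=\Big\{(t,x):\ t>0,\quad t\notin\{t_0-\ell,\ t_0,\ t_0+\ell T\},\quad\int f(t,x,v)\dd v>0\Big\}.
\]
Its energy is non-increasing, so \eqref{final} gives \eqref{small-loss}. This proves Proposition \ref{prop-sub}. \hfill$\square$

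\end{document}
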